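# Approximately counting colourings of bipartite graphs is NP-hard beyond the tree threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\ge3$, we prove that approximately counting the proper $q$-colourings of a bipartite graph is NP-hard. Previously the problem was known to be #BIS-hard, but not NP-hard. Hardness holds within an exponential factor, on $\Delta$-regular bipartite graphs of any fixed girth, for every $\Delta>q$. It extends to the antiferromagnetic Potts model at every temperature below the tree uniqueness threshold. For odd $q$, hardness throughout this range was open even on general graphs. The proof builds on Goldberg and Jerrum's use of a first-order phase transition as a bistable gadget.

## 1. Introduction

For a graph $G=(V,E)$, an integer $q\ge3$ and a real $0\le B<1$, the antiferromagnetic Potts partition function is
$$Z(G)=\sum_{\sigma:V\to[q]}B^{\,|\{uv\in E:\ \sigma_u=\sigma_v\}|}.$$
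At $B=0$ it counts proper $q$-colourings. The Gibbs distribution gives each $\sigma$ probability proportional to its term.

### Previous results

**Bipartite graphs.** Dyer, Goldberg, Greenhill and Jerrum [3] showed that approximately counting $q$-colourings of bipartite graphs is at least as hard as #BIS, the problem of approximately counting independent sets in bipartite graphs. Whether it is NP-hard remained open. Goldberg and Jerrum [10] record that no approximation-preserving (AP) reduction from #SAT "has been discovered (despite some effort!)". The distinction matters, since #BIS is not known to be NP-hard and a subexponential algorithm for it has recently been announced [15].

For maximum degree $\Delta$, Galanis, Štefankovič, Vigoda and Yang [8] proved #BIS-hardness when $q\le\Delta/(2\ln\Delta)$. They asked for an extension to all $q<\Delta$.

**General graphs.** The uniqueness threshold on the $\Delta$-regular tree is $B=1-q/\Delta$ [11, 14]. Galanis, Štefankovič and Vigoda [7] proved inapproximability for $B<1-q/\Delta$ on triangle-free $\Delta$-regular graphs, provided that $q$ is **even**. For odd $q$ and $B=0$, hardness follows from that of deciding colourability when $\Delta\ge q+\lceil\sqrt q\rceil-1$ [5]. Neither result applies to bipartite graphs.

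### New results

**Theorem 1.** Fix integers $\Delta>q\ge3$ and $g\ge3$, and a real $B$ with $0\le B<1-q/\Delta$. There is $c>0$ such that it is NP-hard to approximate $Z(G)$ within a factor $e^{c|V(G)|}$ on $\Delta$-regular bipartite graphs of girth at least $g$.

**Corollary 2.** For every $q\ge3$, counting $q$-colourings of bipartite graphs is AP-equivalent to #SAT, even on $(q+1)$-regular graphs.

This settles the question left open in [3, 10]. It answers the question of [8] with NP-hardness in place of #BIS-hardness, and it removes the parity restriction from [7].

The range is nearly optimal: colourings of graphs of sufficiently large girth admit an FPRAS when $q\ge\Delta+3$ [2]. We do not treat the boundary $B=1-q/\Delta$, and we make no claim about #BIS itself.

### The method

Goldberg and Jerrum [9] tune a ferromagnetic clique to its first-order transition. There it acts as a *switch*: it is either disordered ("off") or ordered in one colour ("on").

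We put such switches on both sides of a bipartite graph. The colour constraints can all be satisfied simultaneously, but the on/off variables can be frustrated, and they encode Max-Cut (Sections 3 and 4).

To reach the tree threshold, we use a second first-order transition. A slightly unbalanced, nearly critical random bipartite graph orders into $q$ phases, one per colour, whatever the parity of $q$. Such a graph can stand in for a single spin of large degree (Sections 5 and 6).

The use of random bipartite graphs as phase gadgets follows Sly [12], and our first-moment functional is a variant of the matrix-norm formula of [7]. No second-moment argument is needed. All gadgets have constant size, so their existence suffices for a deterministic reduction.

## 2. Preliminaries

Fix $q,\Delta,B,g$ as in Theorem 1, and put
$$d=\Delta-1,\qquad \theta=\frac{1-B}{q-1+B}.$$
The hypothesis on $B$ is equivalent to
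$$1/d<\theta\le 1/(q-1).\tag{1}$$

For $x\in\mathbb R^q$, write $\langle x\rangle=\frac1q\sum_cx_c$. Products and functions of vectors are taken coordinatewise, and $\|x\|=\langle x^2\rangle^{1/2}$. Let $v_a=qe_a-\mathbf 1$ for $a\in[q]$, let $v_0=0$, and define
$$K(a,b)=\langle v_av_b\rangle .$$
For colours $a,b\in[q]$ we have $K(a,b)=q\mathbf 1[a=b]-1$, and the Potts edge weight is proportional to $1-\theta K(a,b)$. Weights of this form compose in series:
$$\frac1q\sum_{c=1}^q(1+\lambda K(a,c))(1+\lambda'K(c,b))=1+\lambda\lambda'K(a,b).\tag{2}$$

The *magnetisation* of a list of colours is the average of the corresponding vectors $v_a$. It lies in the simplex
$$\mathcal X=\{x:\langle x\rangle=0,\ x\ge-1\}.$$
By Cauchy–Schwarz, for $a,b\in\{0,\dots,q\}$ and $\eta\le1$,
$$\|x-v_a\|,\ \|y-v_b\|\le\eta\quad\Longrightarrow\quad|\langle xy\rangle-K(a,b)|\le3\sqrt q\,\eta.\tag{3}$$

### Signed systems

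A *signed system* $S$ is a simple graph $(U,F)$ with the following data.

- Each site $u\in U$ has a side, left or right.
- Each site is a *spin* or a *switch*. A spin has a state $\tau_u$ uniform on $[q]$. A switch of weight $w>0$ has a state $\tau_u\in\{0,1,\dots,q\}$ with probabilities proportional to $(1,w,\dots,w)$.
- Each edge $e$ has a coupling $J_e$. It is positive if the ends of $e$ are on the same side, and negative otherwise.

With the states independent, define
$$Z(S)=\mathbb E\exp\Big(\sum_{uv\in F}J_{uv}K(\tau_u,\tau_v)\Big).$$
A family of signed systems is *bounded* if its degrees are bounded and its couplings and weights come from a fixed finite set.

For instances of size $n$, an *offset* is a quantity $\sum_{j=1}^rc_jn_j$, where $r$ and the reals $c_j$ are constants, and the $n_j=O(n)$ are integers computable in polynomial time. Using fixed rational approximations to the $c_j$, an offset can be computed within $\varepsilon n$ for any fixed $\varepsilon>0$.

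**Lemma 3 (replacement).** Let $(U,F)$ have maximum degree at most $D$, and let its sites carry independent random variables. For each edge $e$, let $f_e,f'_e$ be functions of the variables at its ends, with $|f_e|,|f'_e|\le M$. Suppose that
$$\Pr(|f_e-f_e'|>\eta)\le\eta e^{-(4D+2)M}\quad\text{for all }e.$$
Then $\big|\log\mathbb Ee^{\sum f_e}-\log\mathbb Ee^{\sum f'_e}\big|\le2\eta|F|$.

*Proof.* Replace $f_e$ by $f'_e$ one edge at a time. Before replacing $e=uv$, tilt the product measure by the exponential of the current sum. At most $2D$ terms involve $u$ or $v$. So, given all other variables, the tilted law at $(u,v)$ has density at most $e^{4DM}$ with respect to the untilted law.

The replacement multiplies the expectation by the tilted mean of $e^{f'_e-f_e}$. This is at most
$$e^\eta+e^{2M}e^{4DM}\cdot\eta e^{-(4D+2)M}\le e^{2\eta}.$$
The reverse bound is symmetric. ∎

## 3. Switches encode Max-Cut

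Let $H$ be an $n$-vertex graph with maximum degree at most 3 and no isolated vertices. Let $\operatorname{mc}(H)\ge n/4$ be its maximum cut size. Approximating $\operatorname{mc}(H)$ within some fixed ratio is NP-hard [1]. Hence there is $\varepsilon_0>0$ such that approximating it within additive error $\varepsilon_0n$ is NP-hard.

Put $\nu=q^2-3q+3$ and $\omega=(q-1)/\sqrt\nu$. Since $(q-1)^2-\nu=q-2$, we have $\omega>1$.

**Proposition 4.** There is a constant $C_q$, depending only on $q$, with the following property. For every fixed integer $k\ge1$, one can construct in polynomial time a signed system $S_H$ with $O(n)$ sites, from a bounded family, such that
$$|\log Z(S_H)-\text{offset}-k\log\omega\cdot\operatorname{mc}(H)|\le C_qn.$$

*Proof.* For a switch state $X$, write $\bar X=\mathbf 1[X\ne0]$. For large $J$, we use four soft constraints.

| Constraint | Sites | Factor | Satisfied when |
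|---|---|---|---|
| $a=b$ | spins, same side | $e^{J(K(a,b)-q+1)}$ | $a=b$ |
| $a\ne b$ | spins, opposite sides | $e^{-J(K(a,b)+1)}$ | $a\ne b$ |
| $X$ controls $a$ | switch and spin, same side | $e^{J(K(X,a)-(q-1)\bar X)}$ | $X\in\{0,a\}$ |
| $X$ is linked to $Y$ | switches, opposite sides | $e^{-J(K(X,Y)+(\bar X+\bar Y)/2)}$ | both are $0$, or they are distinct colours |

Each factor equals 1 when its constraint is satisfied, and is at most $e^{-J/2}$ otherwise. Each is a permitted coupling, multiplied by a constant and by factors that can be absorbed into switch weights.

For each vertex $v$ of $H$, create a left spin $a_v$, a right spin $b_v$, a left switch $X_v$ and a right switch $Y_v$. Impose
$$a_v\ne b_v,\qquad X_v\text{ controls }a_v,\qquad Y_v\text{ controls }b_v,\qquad X_v\text{ is linked to }Y_v.$$

Orient the edges of $H$ arbitrarily. For each edge $uv$, impose $a_u=a_v$ and $b_u=b_v$, and add $k$ *probes*. A probe consists of a new left spin $y$ and a new right spin $z$, with
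$$y\ne z,\qquad y\ne b_u,\qquad z\ne a_u,\qquad X_u\text{ controls }y,\qquad Y_v\text{ controls }z.$$
Each probe also contributes the factor $\nu^{(\bar X_u+\bar X_v-2)/2}$, which is absorbed into the switch weights up to a constant.

This defines $S_H$. Let $W$ be the sum, over all states, of the product of the listed factors. Then $\log W-\log Z(S_H)$ is an offset.

Suppose the constraints at $u$ and $v$, and the two equalities between them, are satisfied. Write $a\ne b$ for the common reference colours. Count the satisfying states of one probe.

- If $\bar X_u=\bar X_v=0$, there are $(q-1)^2-(q-2)=\nu$.
- If exactly one of $\bar X_u,\bar X_v$ is 1, then $y=a$ or $z=b$ is forced, and there are $q-1$.
- If both are 1, the only one is $(y,z)=(a,b)$.

Including the extra factor, their total weight is $\omega^{\mathbf 1[\bar X_u\ne\bar X_v]}$. Choosing the switches according to a maximum cut therefore gives $W\ge\omega^{k\operatorname{mc}(H)}$.

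For the upper bound, let $t_v=(a_v,b_v,X_v,Y_v)$ and sum out the probes:
$$W=\sum_{(t_v)}\prod_vh(t_v)\prod_{uv}T(t_u,t_v).$$
Here $h\le1$ is the product of the four vertex factors, and $T$ collects the factors belonging to an edge. Since degrees are at most 3, each term is at most
$$\prod_{uv}\big(h(t_u)h(t_v)\big)^{1/3}\,T(t_u,t_v).$$
As $J\to\infty$, each factor here tends to $0$ or to $\omega^{k\mathbf 1[\bar X_u\ne\bar X_v]}$. Fix $J$, independently of $H$, so that each is at most $2\omega^{k\mathbf 1[\bar X_u\ne\bar X_v]}$. Then
$$W\le(q+1)^{4n}\,2^{3n/2}\,\omega^{k\operatorname{mc}(H)}.\qquad∎$$

## 4. Building switches from phase coexistence

This section is a spin version of the bistable gadget of [9], including its tuning by the intermediate value theorem.

The Curie–Weiss Potts measure on $[q]^N$ has weights
$$\exp\Big(\frac\beta N\sum_{i<j}K(\tau_i,\tau_j)\Big)\ \propto\ e^{\beta N\|m\|^2/2},$$
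where $m$ is the magnetisation. By Stirling's formula, for attainable $x$, the probability that $m=x$ is proportional to $e^{N\Phi_\beta(x)+O(\log N)}$, where
$$\Phi_\beta(x)=\tfrac\beta2\|x\|^2-\langle(1+x)\log(1+x)\rangle .$$

We use the following classical fact [4], stated in our normalisation. Put
$$\beta_c=\frac{2(q-1)\log(q-1)}{q(q-2)},\qquad\rho_0=\frac{q-2}{q-1}.$$
Then the maximisers of $\Phi_{\beta_c}$ on $\mathcal X$ are exactly the $q+1$ points $\rho_0v_a$ with $a\in\{0,\dots,q\}$. In particular, the maximum is $0$.

Define the *phase* of a configuration to be the $a\in\{0,\dots,q\}$ minimising $\|m/\rho_0-v_a\|$, with ties broken uniformly at random.

**Lemma 5.** For all $w,\eta,\xi>0$, there are $N$ and $\beta>0$ such that the phase $a$ has exactly the law of a switch of weight $w$, and
$$\Pr(\|m/\rho_0-v_a\|>\eta)\le\xi.$$

*Proof.* Assume $\eta<1/2$. Take open balls of radius $\eta\rho_0$ around the $q+1$ maximisers. Outside these balls, $\Phi_\beta$ is bounded above by a negative constant, uniformly for $\beta$ in a small interval $I=[\beta_c-\varepsilon,\beta_c+\varepsilon]$. Since $\Phi_\beta(0)=0$, the probability that $m$ lies outside the balls tends to zero as $N\to\infty$, uniformly on $I$.

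At the left end of $I$, we have $\Phi_\beta(x)\le-\varepsilon\|x\|^2/2$, so $\Pr(a=0)\to1$. At the right end, $\Phi_\beta\le\varepsilon\eta^2\rho_0^2/2$ on the ball around $0$, whereas $\Phi_\beta(\rho_0v_1)=\varepsilon(q-1)\rho_0^2/2$. So there $\Pr(a=0)\to0$.

For large $N$, continuity gives $\beta\in I$ with $\Pr(a=0)=1/(1+qw)$. The other phases are equally likely by symmetry. ∎

**Proposition 6.** Fix a bounded family of signed systems and $\varepsilon>0$. Each member $S$, with site set $U$, can be mapped in polynomial time to a system $S'$ with no switches and $O(|U|)$ sites, from another bounded family, such that
$$|\log Z(S')-\log Z(S)-\text{offset}|\le\varepsilon|U|.$$

*Proof.* Let $D$ bound the degrees, and let $J_0$ bound the absolute values of the couplings.

Replace each switch $u$ by a clique of $N_u$ spins on the same side, as in Lemma 5, and put $\rho_u=\rho_0$. Regard each original spin as a clique with $N_u=\rho_u=1$, whose phase is its state. Replace each edge $e=uv$ by all edges between the two cliques, each with coupling $J_e/(\rho_u\rho_vN_uN_v)$. All couplings have permitted signs.

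Up to an offset, $\log Z(S')$ equals $\log\mathbb Ee^{\sum f_e}$. Here the cliques have independent Curie–Weiss laws, and
$$f_e=J_e\langle m_um_v\rangle/(\rho_u\rho_v).$$
Let $f'_e=J_eK(a_u,a_v)$, where $a_u,a_v$ are the phases. Then $\mathbb Ee^{\sum f'_e}=Z(S)$.

Both $f_e$ and $f'_e$ are bounded by $M=qJ_0/\rho_0^2$, which does not depend on the clique sizes. By (3), we can choose the two tolerances in Lemma 5 so that Lemma 3 applies with $\eta=\varepsilon/D$. Since $2|F|\le D|U|$, this gives the claim. ∎

## 5. A bounded-degree gadget with $q$ phases

A *gadget* is a bipartite graph $\Gamma$ together with a list of left vertices. The entries of the list are called *ports*. Repetitions are allowed, but the degree of any vertex plus its multiplicity in the list must be at most $\Delta$. Write $m(\sigma)$ for the magnetisation of the port colours.

**Proposition 7.** For every $\eta>0$, there is $\rho\ne0$ with the following property. For all $\xi>0$ and $P$, there is a gadget of girth at least $g$, with at least $P$ ports, whose Gibbs distribution satisfies
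$$\Pr\Big(\min_{a\in[q]}\|m/\rho-v_a\|\ge\eta\Big)\le\xi.$$

It is important that $\rho$ does not depend on $\xi$ or $P$.

### 5.1 A variational problem

Put $p=\Delta/d$. For $0<s\le1$ and $0<t<\theta$, define on $\mathcal X$
$$\Psi_{s,t}(x)=s\log\langle(1-tx)^\Delta\rangle-d\log\langle(1+x)^p\rangle .$$
Here $1-tx>0$ by (1), because $x\le q-1$.

**Lemma 8.** For every $\eta>0$, there are a rational $s\in(0,1)$, a real $t\in(0,\theta)$ and a real $\rho\ne0$ with the following property. Every maximiser $x$ of $\Psi_{s,t}$ has all coordinates greater than $-1$, and satisfies $\|x/\rho-v_a\|<\eta$ for some $a\in[q]$.

*Proof.* **Step 1: the critical point.** Let $\Psi_0=\Psi_{1,1/d}$. For $-1\le z\le q-1$, put
$$\varphi(z)=(1+z)^p-1-pz,\qquad\psi(z)=(1-z/d)^\Delta-1+pz.$$
Then
$$\Psi_0(x)=\log(1+\langle\psi(x)\rangle)-d\log(1+\langle\varphi(x)\rangle).$$
Both $\varphi$ and $\psi$ vanish at $0$, as do their first derivatives. For $z>-1$,
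$$d\cdot\varphi''(z)=p\big((1+z)^{-1/d}\big)^{d-1},\qquad\psi''(z)=p(1-z/d)^{d-1}.$$
Convexity of $(1+z)^{-1/d}$ gives $(1+z)^{-1/d}\ge1-z/d>0$. Hence $\psi\le d\varphi$.

For $x\ne0$, we have $\langle\varphi(x)\rangle>0$, and therefore
$$1+\langle\psi(x)\rangle\le1+d\langle\varphi(x)\rangle<(1+\langle\varphi(x)\rangle)^d.$$
Thus $\Psi_0(x)<0$ for all $x\ne0$.

The formulas for the second derivatives also give
$$\psi(z)=\tfrac p2z^2-\kappa_3z^3+O(z^4),\qquad d\varphi(z)-\psi(z)=\kappa_4z^4+O(|z|^5),$$
where
$$\kappa_3=\frac{p(d-1)}{6d}>0,\qquad\kappa_4=\frac{p^2(d-1)}{24d}>0.$$
The quadratic terms of the two logarithms contribute $-\frac{p^2}8(1-\frac1d)\langle x^2\rangle^2=-3\kappa_4\langle x^2\rangle^2$ at leading order. So
$$\Psi_0(x)=-\kappa_4\big(\langle x^4\rangle+3\langle x^2\rangle^2\big)+O(\|x\|^5).\tag{4}$$
By compactness, $\Psi_0(x)\le-c_0\|x\|^4$ on $\mathcal X$ for some $c_0>0$.

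**Step 2: a perturbation.** Fix a rational $\zeta>0$. For small rational $\delta>0$, set
$$t=\frac{1+\delta}d,\qquad s=\frac{1-\zeta\delta^2}{(1+\delta)^2}.$$
Then $0<s<1$, and $t<\theta$ by (1). This is where the threshold is needed.

Let $\Lambda(x)=\log\langle(1-x/d)^\Delta\rangle$. It is analytic on a neighbourhood of $\mathcal X$. On the hyperplane $\langle x\rangle=0$,
$$\Lambda(x)=\tfrac p2\langle x^2\rangle-\kappa_3\langle x^3\rangle+R(x),$$
with $R(x)=O(\|x\|^4)$ and $\nabla R(x)=O(\|x\|^3)$. Since $\Psi_{s,t}(x)-\Psi_0(x)=s\Lambda((1+\delta)x)-\Lambda(x)$, we obtain, uniformly on $\mathcal X$,
$$\Psi_{s,t}(x)=\Psi_0(x)-\tfrac p2\zeta\delta^2\langle x^2\rangle-\kappa_3\delta\langle x^3\rangle+O(\delta^2\|x\|^3+\delta\|x\|^4).\tag{5}$$

In particular, $\Psi_{s,t}(x)\le-c_0\|x\|^4+O(\delta\|x\|^3)$. As $\Psi_{s,t}(0)=0$, every maximiser has norm $O(\delta)$. So its coordinates exceed $-1$ when $\delta$ is small.

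By (4) and (5), as $\delta\to0$, the function $\delta^{-4}\Psi_{s,t}(\delta y)$ converges locally uniformly on $\{\langle y\rangle=0\}$ to
$$L_\zeta(y)=-\tfrac p2\zeta\langle y^2\rangle-\kappa_3\langle y^3\rangle-\kappa_4\big(\langle y^4\rangle+3\langle y^2\rangle^2\big).$$
Consequently the maximisers of $\Psi_{s,t}$, divided by $\delta$, approach the set of maximisers of $L_\zeta$.

**Step 3: the first-order transition of $L_\zeta$.** Write $y=-ru$, with $r\ge0$, $\langle u\rangle=0$ and $\|u\|=1$. Put $\gamma=\langle u^3\rangle$.

Expanding $\langle(u^2-\gamma u-1)^2\rangle\ge0$ gives Pearson's inequality $\langle u^4\rangle\ge\gamma^2+1$. Equality holds when $u$ takes only two values.

By Lagrange multipliers, any $u$ that maximises $\gamma$ takes only two values. If the larger value occurs $j$ times, then $\gamma=(q-2j)/\sqrt{j(q-j)}$, which is strictly decreasing in $j$. Hence
$$\gamma\le\gamma_*:=\frac{q-2}{\sqrt{q-1}},$$
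with equality exactly at $u=v_a/\sqrt{q-1}$ for $a\in[q]$. Note that $\gamma_*>0$, because $q\ge3$.

Completing the square gives
$$L_\zeta(-ru)\le r^2\Big[-\tfrac p2\zeta+\kappa_3\gamma r-\kappa_4(\gamma^2+4)r^2\Big]\le r^2\Big[-\tfrac p2\zeta+\frac{\kappa_3^2\max(\gamma,0)^2}{4\kappa_4(\gamma^2+4)}\Big].$$
The last fraction is strictly increasing for $\gamma\ge0$. Define $\zeta_*,r_*>0$ by
$$\tfrac p2\zeta_*=\frac{\kappa_3^2\gamma_*^2}{4\kappa_4(\gamma_*^2+4)},\qquad r_*=\frac{\kappa_3\gamma_*}{2\kappa_4(\gamma_*^2+4)}.$$
Then $L_{\zeta_*}\le0$, with equality exactly at $0$ and at the $q$ points $y_a=-r_*v_a/\sqrt{q-1}$.

For $0<\zeta<\zeta_*$,
$$L_\zeta(y)=L_{\zeta_*}(y)+\tfrac p2(\zeta_*-\zeta)\|y\|^2.$$
Comparison with $y_1$ shows that every maximiser of $L_\zeta$ has norm at least $r_*$. The quartic term keeps these maximisers uniformly bounded. As $\zeta\uparrow\zeta_*$, their limit points are therefore nonzero maximisers of $L_{\zeta_*}$, that is, points $y_a$.

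Choose $\zeta$ close enough to $\zeta_*$, then choose $\delta$ small enough, and put $\rho=-\delta r_*/\sqrt{q-1}$. ∎

### 5.2 The first moment

Fix $s,t,\rho$ from Lemma 8. Write $\Psi=\Psi_{s,t}$ and $\Psi^*=\max\Psi\ge0$. The closed set
$$A=\{x\in\mathcal X:\ \|x/\rho-v_a\|\ge\eta\text{ for all }a\in[q]\}$$
contains no maximiser of $\Psi$.

For $n$ such that $sn$ is an integer, put $N=\Delta n$. Build a random multigraph $\Gamma$ with ports as follows.

1. Take $n$ left vertices with $\Delta$ half-edges each.
2. Take $sn$ right vertices with $\Delta$ *slots* each, and $(1-s)N$ further *port slots*.
3. Match half-edges to slots by a uniformly random bijection. Half-edges matched to port slots give the ports.
4. Declare each non-port slot *active* independently with probability $t/\theta$. Only active slots give edges.

With $\sigma$ uniform over all colour assignments, put
$$Y_A(\Gamma)=\mathbb E_\sigma\Big[\mathbf 1[m(\sigma)\in A]\prod_{uv\in E(\Gamma)}(1-\theta K(\sigma_u,\sigma_v))\Big].$$
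Define $Y(\Gamma)$ in the same way without the indicator. Then $Y_A/Y$ is the Gibbs probability that $m\in A$.

**Lemma 9.** There is $c_1>0$ such that, for large $n$,
$$\mathbb EY_A\le e^{n(\Psi^*-c_1)}\qquad\text{and}\qquad\mathbb EY\ge e^{n\Psi^*-o(n)}.$$

*Proof.* The left colours and the bijection induce a colouring $\tau\in[q]^N$ of the slots. Averaging over the activity variables and the right colours gives it the weight
$$w(\tau)=\prod_{\text{right vertices }j}\Big\langle\prod_{\text{slots }i\text{ of }j}(1-tv_{\tau_i})\Big\rangle .$$

Call the vector $\alpha$ of colour frequencies of $\tau$ its *type*. Only types with $n\alpha$ integral can occur. A particular $\tau$ of such a type has probability
$$q^{-n}\binom n{n\alpha}\Big/\binom N{N\alpha}=e^{O(\log n)}q^{-n}\prod_c\alpha_c^{dn\alpha_c}=e^{O(\log n)}q^{-n}\prod_{i=1}^N\alpha_{\tau_i}^{1/p}.$$
Define $x=x(\alpha)\in\mathcal X$ by $1+x=\alpha^{1/p}/\langle\alpha^{1/p}\rangle$. Equivalently, $\alpha=(1+x)^p/(q\langle(1+x)^p\rangle)$. The probability becomes
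$$e^{O(\log n)}\langle(1+x)^p\rangle^{-dn}\prod_i\frac{1+x_{\tau_i}}q .$$

For any $x\in\mathcal X$, we have $\sum_a\frac{1+x_a}qv_a=x$. It follows that
$$\sum_{\tau\in[q]^N}w(\tau)\prod_i\frac{1+x_{\tau_i}}q=\langle(1-tx)^\Delta\rangle^{sn}.$$
Let $Q_x$ be the probability measure on $[q]^N$ proportional to these summands. We have shown that
$$\mathbb EY_A=e^{O(\log n)}\sum_{\alpha:\ n\alpha\text{ integral}}e^{n\Psi(x(\alpha))}\,Q_{x(\alpha)}(\text{type}=\alpha,\ m\in A).\tag{6}$$
The same formula holds for $\mathbb EY$ without the condition on $m$. The sum has polynomially many terms.

Under $Q_x$, the port slots and the blocks of slots belonging to right vertices are all mutually independent. Each port has law $(1+x)/q$, so $m$ has mean $x$.

*Upper bound.* Let $2\varepsilon>0$ be a lower bound on the distance from $A$ to the set of maximisers. If $x$ is within $\varepsilon$ of a maximiser, Hoeffding's inequality gives $Q_x(m\in A)\le e^{-\Omega(n)}$, uniformly in $x$. For all other $x$, compactness gives $\Psi(x)\le\Psi^*-\Omega(1)$. Now apply (6).

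*Lower bound.* Let $x^*=x(\alpha^*)$ be a maximiser. On positive vectors $f$, consider
$$\frac1n\log\sum_\tau w(\tau)\prod_i\frac{f_{\tau_i}}q-d\log\langle f^p\rangle .$$
This function is invariant under scaling $f$, and equals $\Psi(x)$ at $f=1+x$. It is therefore stationary at the positive vector $1+x^*$. Differentiating in $\log f_c$ shows that the expected number of slots of colour $c$ under $Q_{x^*}$ is $N\alpha^*_c$.

By Chebyshev's inequality, with $Q_{x^*}$-probability at least $1/2$, all colour counts are within $O(\sqrt n)$ of these means. Choose a type $\alpha^{(n)}=\alpha^*+O(1/n)$ with $n\alpha^{(n)}$ integral. Each colouring just described can be changed in $O(\sqrt n)$ slots so that it has type $\alpha^{(n)}$.

Changing one slot changes the probability by a bounded factor, since $t<\theta$ and $x^*>-1$. Each resulting colouring has at most $n^{O(\sqrt n)}$ preimages. Hence
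$$Q_{x^*}(\text{type}=\alpha^{(n)})\ge e^{-o(n)}.$$
Replacing $x^*$ by $x(\alpha^{(n)})=x^*+O(1/n)$ changes both $Q_x$ and $e^{n\Psi(x)}$ by bounded factors. The term $\alpha=\alpha^{(n)}$ in the formula for $\mathbb EY$ gives the lower bound. ∎

### 5.3 Proof of Proposition 7

Obtain $\Gamma'$ from $\Gamma$ by deleting every edge that lies on a cycle of length less than $g$. This includes parallel edges. For a small $\varepsilon>0$, let $\mathcal E$ be the event that at most $\varepsilon n$ edges are deleted.

We first bound $\Pr(\mathcal E^c)$. Degrees are bounded, so on $\mathcal E^c$ there are $j=\lceil\varepsilon'n\rceil$ vertex-disjoint short cycles, for some constant $\varepsilon'>0$. We may assume $gj\le N/2$.

There are at most $(\Delta^2n)^\ell$ potential cycles of length $\ell$. Any specified $i\le N/2$ pairs belong to the bijection with probability at most $(2/N)^i$. Therefore
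$$\Pr(\mathcal E^c)\le\frac1{j!}\Big(\sum_{\ell<g}(2\Delta)^\ell\Big)^j=e^{-\Omega(n\log n)}.$$

Every edge factor lies in $[0,2]$. So $Y(\Gamma)\le2^N$ always, and $Y(\Gamma)\le2^{\varepsilon n}Y(\Gamma')$ on $\mathcal E$. By Lemma 9,
$$\mathbb E[Y(\Gamma')\mathbf 1_{\mathcal E}]\ge2^{-\varepsilon n}e^{n\Psi^*-o(n)}.\tag{7}$$

For a fixed set $I$ of non-port slots, let $\Gamma-I$ be obtained by deactivating them. It has the law of $\Gamma$ conditioned on all slots in $I$ being inactive. Hence
$$\mathbb EY_A(\Gamma-I)\le(1-t/\theta)^{-|I|}\,\mathbb EY_A(\Gamma).$$
Summing over all $I$ with $|I|\le\varepsilon n$ gives
$$\mathbb E[Y_A(\Gamma')\mathbf 1_{\mathcal E}]\le\sum_{i\le\varepsilon n}\binom Ni(1-t/\theta)^{-i}\,e^{n(\Psi^*-c_1)}.\tag{8}$$

For small enough $\varepsilon$ and all large $n$, the right side of (8) is at most $e^{-c_1n/2}$ times the right side of (7). Thus some outcome satisfies $Y_A(\Gamma')\le e^{-c_1n/2}Y(\Gamma')$. Here $Y(\Gamma')>0$, because $\Gamma'$ is bipartite.

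This gadget has girth at least $g$ and has $(1-s)\Delta n$ ports. Taking $n$ large proves the proposition. ∎

## 6. From signed systems to bipartite graphs

Proposition 7 controls only the average of the port colours. This is enough, because we couple gadgets through many long paths, each of which has a very weak effect.

**Proposition 10.** Fix a bounded family of signed systems without switches, and $\varepsilon>0$. Each member $S$, with site set $U$, can be mapped in polynomial time to a bipartite graph $G$ with $O(|U|)$ vertices, maximum degree at most $\Delta$ and girth at least $g$, such that
$$|\log Z(G)-\log Z(S)-\text{offset}|\le\varepsilon|U|.$$

*Proof.* Let $D$ bound the degrees, and let $J_0$ bound the absolute values of the couplings. Put $\eta=\varepsilon/D$. Choose $0<\eta_1\le1$ with $3\sqrt qJ_0\eta_1\le\eta/3$, and take $\rho$ from Proposition 7 for accuracy $\eta_1$. Put
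$$M=2qJ_0\max(1,\rho^{-2}),\qquad\xi_0=\eta e^{-(4D+2)M}.$$
We will choose an integer $\ell\ge g$, and a gadget $\Gamma$ from Proposition 7 with parameters $\xi,P$. Implied constants in the estimates below do not depend on $\ell$, $\xi$ or $P$.

**Construction.** Take one copy of $\Gamma$ for each site, exchanging its two sides if the site is on the right. For an edge $e$, choose $\ell_e\in\{\ell,\ell+1\}$ to be even if $J_e>0$ and odd otherwise. Put
$$\lambda_e=(-\theta)^{\ell_e},\qquad k_e=\Big\lfloor\frac{J_e}{\rho^2\lambda_e}\Big\rfloor .$$
Join the two copies by $k_e$ paths of length $\ell_e$, with new internal vertices. The paths end at ports $i_1,\dots,i_{k_e}$ of the first copy and $i'_1,\dots,i'_{k_e}$ of the second.

The parities make $G$ bipartite. Any cycle not inside a copy of $\Gamma$ contains a whole path, so the girth is at least $g$.

By (2), $\log Z(G)$ equals an offset plus $\log\mathbb Ee^{\sum f_e}$. Here the copies have independent Gibbs distributions, and
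$$f_e(\sigma,\sigma')=\sum_{j=1}^{k_e}\log\big(1+\lambda_eK(\sigma_{i_j},\sigma'_{i'_j})\big).$$
Let $a(\sigma)\in[q]$ minimise $\|m(\sigma)/\rho-v_a\|$, with ties broken uniformly at random. By colour symmetry, $a(\sigma)$ is uniform on $[q]$. So the functions $f'_e=J_eK(a(\sigma),a(\sigma'))$ satisfy $\mathbb Ee^{\sum f_e'}=Z(S)$.

Once $q\theta^\ell\le1/2$, we have $|f_e|\le2qk_e|\lambda_e|\le M$. Also $|f'_e|\le M$.

**Random ports.** Suppose the ports are chosen independently and uniformly. For fixed $\sigma,\sigma'$, the mean of $K(\sigma_{i_j},\sigma'_{i'_j})$ is $\langle m(\sigma)m(\sigma')\rangle$. Moreover,
$$k_e\lambda_e=J_e/\rho^2+O(\theta^\ell),\qquad k_e\lambda_e^2=O(\theta^\ell).$$
Hence, over the choice of ports,
$$\mathbb Ef_e=J_e\langle m(\sigma)m(\sigma')\rangle/\rho^2+O(\theta^\ell),\qquad\operatorname{Var}f_e=O(\theta^\ell).$$
Now let $\sigma,\sigma'$ be random as well. Chebyshev's inequality, Proposition 7 and (3) give, for large $\ell$,
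$$\Pr(|f_e-f'_e|>\eta)\le2\xi+O(\theta^\ell).\tag{9}$$

**Fixing the ports.** Orient the edges of $S$, and properly edge-colour $S$ greedily with $2D$ colours. The *class* of an edge is the pair consisting of its colour and its coupling. The number $T$ of possible classes is a constant. Make one random choice of ports for each class, and use it for all edges of that class.

Choose $\ell$ and $\xi$ so that the right side of (9) is at most $\xi_0/(3T)$. By Markov's inequality, with probability at least $2/3$ over the ports, every class satisfies
$$\Pr(|f_e-f'_e|>\eta\mid\text{ports})\le\xi_0.$$
The total number of ports to be chosen is now fixed. Take $P$ so large that they are distinct entries of the port list with probability at least $2/3$. Fix a choice with both properties. This choice does not depend on $S$.

Edges at the same site have distinct classes, so each port of each copy is used at most once. Thus $G$ has maximum degree at most $\Delta$. Lemma 3 gives the required estimate. ∎

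**Lemma 11.** Fix $\varepsilon>0$. A bipartite graph $G$ of maximum degree at most $\Delta$ and girth at least $g$ can be mapped in polynomial time to a $\Delta$-regular bipartite graph $G^*$ of girth at least $g$, with $O(|V(G)|)$ vertices, such that
$$|\log Z(G^*)-2\log Z(G)-\text{offset}|\le\varepsilon|V(G)|.$$

*Proof.* Fix a $\Delta$-regular bipartite graph of girth at least $g$. One exists by [6], after taking a bipartite double cover. Delete one edge, and call its ends the terminals. By colour symmetry and nonnegativity, the partition function of this graph with terminal colours $a,b$ is proportional to $1+\lambda K(a,b)$ for some $|\lambda|\le1$.

A *chain* between two vertices consists of $\ell\ge g$ copies of this graph, joined in series to each other and to the two vertices by $\ell+1$ edges. Every path through a chain has odd length. By (2), a chain contributes a constant times $1+O(\theta^{\ell})$, whatever the colours at its ends.

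Take two copies of $G$, with the sides exchanged in the second. Join each vertex $v$ to its twin by $\Delta-\deg v$ chains. The result is $\Delta$-regular and bipartite, and has girth at least $g$. The estimate holds once $\ell$ is large. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Fix $k$ with
$$\frac{C_q+2}{k\log\omega}<\varepsilon_0.$$
Given an $n$-vertex Max-Cut instance $H$, apply Proposition 4, Proposition 6, Proposition 10 and Lemma 11, in that order.

Each step increases the size by a constant factor. We can therefore choose the tolerances successively so that the last three steps contribute total error at most $n$. We obtain a $\Delta$-regular bipartite graph $G_H$ of girth at least $g$, with at most $Cn$ vertices for a constant $C$, such that
$$|\log Z(G_H)-\text{offset}-2k\log\omega\cdot\operatorname{mc}(H)|\le(2C_q+1)n.$$

Put $c=1/C$. An approximation to $Z(G_H)$ within a factor $e^{c|V(G_H)|}$ determines $\log Z(G_H)$ within $n$. The offset can also be computed within $n$. Together these determine $\operatorname{mc}(H)$ within
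$$\frac{(2C_q+3)n}{2k\log\omega}<\varepsilon_0n,$$
which is NP-hard. ∎

**Proof of Corollary 2.** Apply Theorem 1 with $B=0$ and $\Delta=q+1$. An approximation oracle for these colourings then decides SAT with arbitrarily small error probability. Given a SAT oracle, #SAT has an FPRAS [13]. Hence #SAT AP-reduces to the colouring problem. Conversely, every problem in #P AP-reduces to #SAT [3]. ∎

## References

1. P. Berman and M. Karpinski. On some tighter inapproximability results. *ICALP*, 1999.
2. Z. Chen, K. Liu, N. Mani and A. Moitra. Strong spatial mixing for colorings on trees and its algorithmic applications. *FOCS*, 2023.
3. M. Dyer, L. A. Goldberg, C. Greenhill and M. Jerrum. The relative complexity of approximate counting problems. *Algorithmica* 38, 2004.
4. R. S. Ellis and K. Wang. Limit theorems for the empirical vector of the Curie–Weiss–Potts model. *Stochastic Process. Appl.* 35, 1990.
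5. T. Emden-Weinert, S. Hougardy and B. Kreuter. Uniquely colourable graphs and the hardness of colouring graphs of large girth. *Combin. Probab. Comput.* 7, 1998.
6. P. Erdős and H. Sachs. Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl. *Wiss. Z. Univ. Halle* 12, 1963.
7. A. Galanis, D. Štefankovič and E. Vigoda. Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region. *J. ACM* 62, 2015.
8. A. Galanis, D. Štefankovič, E. Vigoda and L. Yang. Ferromagnetic Potts model: refined #BIS-hardness and related results. *SIAM J. Comput.* 45, 2016. arXiv:1311.4839.
9. L. A. Goldberg and M. Jerrum. Approximating the partition function of the ferromagnetic Potts model. *J. ACM* 59, 2012. arXiv:1002.0986.
10. L. A. Goldberg and M. Jerrum. The complexity of approximately counting tree homomorphisms. *ACM Trans. Comput. Theory* 6, 2014. arXiv:1305.6306.
11. J. Jonasson. Uniqueness of uniform random colorings of regular trees. *Statist. Probab. Lett.* 57, 2002.
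12. A. Sly. Computational transition at the uniqueness threshold. *FOCS*, 2010.
13. L. G. Valiant and V. V. Vazirani. NP is as easy as detecting unique solutions. *Theoret. Comput. Sci.* 47, 1986.
14. *The sharp uniqueness threshold for the antiferromagnetic Potts model on regular trees.* arXiv:2611.32635, 2026.
15. *Approximating #BIS in $\exp(\widetilde O(n^{1/3}))$ time.* arXiv:2611.06657, 2026.
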